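\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\def\R{\mathbb{R}}
\def\i{\mathrm{i}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\be{\beta}
\def\eps{\epsilon}
\def\la{\lambda}
\def\Om{\Omega}
\def\mc{\mathcal}
\def\mf{\mathfrak}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}
{\LARGE\bf On the short distance behaviour of form factor expansions: the staircase Sinh-Gordon model and the unitary minimal series}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}
\medskip
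Continued to complex coupling, the Sinh-Gordon form factors define Al.~Zamolodchikov's staircase model. This paper proves that the $c$-function obtained by summing their series climbs through all the central charges $1-6/(p(p+1))$ of the unitary minimal models as the resonance parameter tends to infinity. In the scattering system attached to each step, the form factors define a stress tensor which generates the corresponding minimal Virasoro module.

\tableofcontents

\section{Introduction}

\subsection{The physical background of the problem}

In the bootstrap approach, a massive integrable quantum field theory in $1+1$ dimensions is specified by its two-body $S$-matrix. One solves functional equations for the form factors \cite{KW,Sm} and writes the correlation functions as series of multiple integrals. These series are adapted to large distances, and no conformal field theory enters their definition. It is nevertheless a basic belief of the subject that they rebuild one at short distances. The standard test is the sum rule of the $c$-theorem \cite{Za,Ca}. If $G$ is the two-point function of the trace of the stress tensor, then
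\begin{equation}\label{cfun}
c(r)=\frac32\int_r^{\infty}t^3G(t)\,\d t
\end{equation}
should interpolate between the central charges of the fixed points met by the renormalisation group trajectory.

A striking instance was found by Al.~Zamolodchikov \cite{AlZ}. He continued the coupling constant $\mf b$ of the Sinh-Gordon $S$-matrix to $\mf b=\frac14+\frac{\i\theta_0}{2\pi}$, which preserves unitarity and creates a resonance. Solving the thermodynamic Bethe Ansatz numerically, he observed for large $\theta_0$ a staircase with plateaux at $\frac12,\frac7{10},\frac45,\dots$. He conjectured that the trajectory visits every unitary minimal model in turn.

The same staircase should be visible in \eqref{cfun}. Ahn, Delfino and Mussardo \cite{ADM} identified the Ising step. Delfino, Mussardo and Simonetti \cite{DMS} summed numerically the first terms for the flow from $\frac7{10}$ to $\frac12$, and Castro-Alvaredo and Fring \cite{CF} found similar plateaux in the homogeneous sine-Gordon models. Dorey, Siviour and Tak\'acs \cite{DST} located the regions of rapidity space responsible for each step and evaluated the first steps numerically; see also \cite{HDT}.

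\subsection{The open mathematical problem}

Kozlowski \cite{Ko} proved that the Sinh-Gordon two-point series converges at real coupling for every $r>0$. His bound is not uniform as $r\to0$, and he lists that limit among the open problems in \cite{KoICM}. Kozlowski and Simon \cite{KS1,KS2} constructed the multi-point series and checked the Wightman axioms, assuming convergence.

Short distances are under control when the series is a Fredholm determinant, as in the Ising model \cite{MTW}. I know of no previous derivation of the central charge of an interacting minimal model from a form factor series. The difficulty is that a rational number has to emerge from infinitely many integrals of transcendental functions. In the staircase model, the dimension of the first relevant integral also grows from one step to the next.

\subsection{The main result}

Let $\theta_0\ge0$, $\mf s=\sin(2\pi\mf b)=\cosh\theta_0$ and
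\begin{equation}\label{Sg}
S(\be)=\frac{\sinh\be-\i\mf s}{\sinh\be+\i\mf s},\qquad g(\la)=1-\frac{\cos(\theta_0\la)}{\cosh(\pi\la/2)} .
\end{equation}
The minimal form factor is
\begin{equation}\label{Fmin}
F(\be)=\exp\Big\{-\int_0^\infty\frac{\d\la}{\la}\,g(\la)\frac{\cos(\la(\i\pi-\be))}{\sinh\pi\la}\Big\},\qquad 0<\Im\be<2\pi .
\end{equation}
It is meromorphic and tends to $1$ as $\Re\be\to\pm\infty$. In the closed strip it has no poles, and its only zeroes are simple ones at $0$ and $2\i\pi$. It satisfies (see \cite[Section 2]{Ko}, continued in $\mf b$)
\begin{equation}\label{Fid}
F(\be)=S(\be)F(-\be),\qquad F(\be+2\i\pi)=F(-\be),\qquad F(\be)F(\be+\i\pi)=\frac{\sinh\be}{\sinh\be+\i\mf s}.
\end{equation}
Put $\mc N=(\mf sF(\i\pi))^{-1/2}$ and $\be_{jl}=\be_j-\be_l$. For a function $w$, define
\begin{equation}\label{Y}
Y_n[w]=\Big(\frac{\i\mc N}{\sqrt{2\pi}}\Big)^{n}\prod_{j<l}F(\be_{jl})\sum_{\eps\in\{\pm1\}^n}\prod_{j}\eps_j\prod_{j<l}\Big\{1+\frac{\i\mf s(\eps_j-\eps_l)}{2\sinh\be_{jl}}\Big\}\sum_{j}\eps_jw(\be_j).
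\end{equation}
The form factors of the trace of the stress tensor \cite{BK,Ko} vanish for odd $n$. For even $n$ they read
\begin{equation}\label{trace}
\mc F_n=(2\pi)^{n/2}\,\frac{\pi m^2}{2\i}\Big(\sum_j\e^{-\be_j}\Big)Y_n[\exp],
\end{equation}
with the usual normalisation $\mc F_2=2\pi m^2F(\be_{12})/F(\i\pi)$. The series of interest is
\begin{equation}\label{G}
G(r)=\sum_{n\ge2}\int_{\R^n}\frac{\d^n\be}{n!\,(2\pi)^n}\,|\mc F_n|^2\prod_{j=1}^n\e^{-mr\cosh\be_j}.
\end{equation}
Let $c_{\theta_0}(r)$ be the associated function \eqref{cfun}, and let
\[
\mf c_k=1-\frac6{(k+2)(k+3)},\qquad k\ge0 .
\]

\begin{theorem}\label{main}
The series \eqref{G} converges for every $r>0$. For each integer $k\ge0$ there is a continuous, strictly decreasing function $\mc C_k$ on $]0;\infty[$ such that
\begin{equation}\label{cross}
\lim_{\theta_0\to\infty}c_{\theta_0}\big(\rho\,\e^{-k\theta_0/2}/m\big)=\mc C_k(\rho),\qquad \mc C_k(0^+)=\mf c_{k+1},\qquad \mc C_k(\infty)=\mf c_k .
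\end{equation}
In particular, for every non-integer $x>0$,
\begin{equation}\label{stair}
\lim_{\theta_0\to\infty}c_{\theta_0}\big(\e^{-x\theta_0/2}/m\big)=1-\frac{6}{(\lceil x\rceil+2)(\lceil x\rceil+3)} .
\end{equation}
\end{theorem}

For large $\theta_0$ the rapidities gather near $0,-\theta_0,-2\theta_0,\dots$. The first $k$ clusters form a scattering system with $k$ species, which I call the chain of length $k$. The second result identifies its conformal content. The terms used in the statement are defined in Section \ref{sec2}.

\begin{theorem}\label{main2}
For every $k\ge1$, the even part of the form factors $Y_n[\exp]$ converges, in the sense of Proposition \ref{limit}, to a vector of the chain of length $k$. This vector determines a Wightman field on the light ray which generates the unitary Virasoro vacuum module $L(\mf c_k,0)$. For each $s\ge1$, the even local vectors of spin $s$ of the chain are exactly those created by the fields of dimension $s$ of that module.
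\end{theorem}

No integral is evaluated in the proof. The central charge is trapped between two bounds, as follows.
\begin{itemize}
\item Lukyanov's free field representation \cite{Lu,BL} is realised on a Hilbert space. Bessel's inequality then bounds the whole series at once, uniformly in $\theta_0$.
\item The same representation turns the form factors into operators attached to the half-line algebras of Schroer and Lechner \cite{Sc,Le}. This yields a stress tensor, so that the Friedan--Qiu--Shenker theorem applies. Each new cluster increases the central charge strictly, which gives the lower bound.
\item The Virasoro descendants solve the form factor equations and have finite norm. Counting such solutions, in the spirit of \cite{CM,Kb,Sm2}, gives the upper bound.
\end{itemize}
The use of half-line algebras to study scaling limits of integrable models is due to Bostelmann, Lechner and Morsella \cite{BLM}, who recovered $c=\frac12$ in the Ising case.

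\subsection*{Outline of the work}

Section \ref{sec2} sets up the Fock spaces and the notion of a local vector. Section \ref{sec3} proves the uniform bounds and takes the limit $\theta_0\to\infty$. Section \ref{sec4} constructs the stress tensor, and Section \ref{sec5} counts the local vectors. The two theorems are proved in Section \ref{sec6}. The appendix contains two auxiliary lemmas.

\section{The staircase model and its chains}\label{sec2}

\subsection{The Fock spaces}

The \emph{staircase} is the system with one species and scattering function $S$. The \emph{chain of length $k$} has species $a=1,\dots,k$ and scattering functions
\begin{equation}\label{chain}
S_{aa}=-1,\qquad S_{a,a+1}(\be)=-S_{a+1,a}(\be)=\frac{\e^\be-\i}{\e^\be+\i},\qquad S_{ab}=1\quad\text{for }|a-b|\ge2 .
\end{equation}
These are the limits of $S(\be+(b-a)\theta_0)$ as $\theta_0\to\infty$. They also describe the $SU(k+1)_2$ homogeneous sine-Gordon model, see \cite{CF}. In both systems $|S_{ab}|\le1$ on $0\le\Im\be\le\pi$, and $S_{ab}(\i\pi-\be)=S_{ba}(\be)$.

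Let $\mf h$ be the Fock space, with vacuum $\Om$, of the Zamolodchikov--Faddeev relations
\begin{equation}\label{ZF}
\begin{aligned}
Z_a^\dagger(\be)Z_b^\dagger(\be')&=S_{ab}(\be-\be')Z_b^\dagger(\be')Z_a^\dagger(\be),\\
Z_a(\be)Z_b^\dagger(\be')&=S_{ba}(\be'-\be)Z_b^\dagger(\be')Z_a(\be)+\delta_{ab}\,\delta(\be-\be').
\end{aligned}
\end{equation}
Scalar products are antilinear in the first slot, and $\omega=\langle\Om,\cdot\,\Om\rangle$. The \emph{components} of a vector are $v_n=\langle v,Z^\dagger_{a_1}(\be_1)\cdots Z^\dagger_{a_n}(\be_n)\Om\rangle$. Thus $\|v\|^2=\sum_n\frac1{n!}\int|v_n|^2$, where a sum over species is understood.

The boost $U(t)$ adds $t$ to all rapidities, and $\sigma_t=\mathrm{Ad}\,U(t)$. Its only invariant vectors are the multiples of $\Om$. The operator $P$ is the sum of $\e^{\be_j}$ over the particles \emph{of species $1$}, which means over all particles in the staircase. Write $\alpha_y=\mathrm{Ad}\,\e^{\i yP}$.

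\subsection{The half-line algebra}

Let $\mc T$ be the space of entire functions that decay faster than any exponential on each horizontal strip. For $f\in\mc T$, put
\[
\Phi_a(f)=\int_\R\big\{f(x-\tfrac{\i\pi}2)Z_a^\dagger(x)+f(x+\tfrac{\i\pi}2)Z_a(x)\big\}\d x .
\]
Let $\mc P$ be the $*$-algebra of polynomials in these operators. Let $\varsigma$ be its automorphism $\Phi_a(f)\mapsto\Phi_a(f(\cdot+2\i\pi))$.

I use the following results of \cite{Le,BuL,LS,AL}.
\begin{itemize}
\item $\Phi_a(f)$ is bounded by $C_f\sqrt{n+1}$ on $n$-particle vectors. It is essentially self-adjoint on $\mc P\Om$ when $f$ is real on $\R$.
\item $\Om$ is cyclic and separating for the von Neumann algebra $\mc M$ generated by these self-adjoint operators.
\item The modular group of $(\mc M,\Om)$ is $\Delta^{\i t}=U(2\pi t)$. In particular $\Delta^{1/4}$ shifts all arguments of a wave function by $\i\pi/2$, and $\Delta A\Om=\varsigma(A)\Om$ for $A\in\mc P$.
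\end{itemize}
With $J$ the modular conjugation, put $\mc P'=J\mc PJ$. This algebra commutes with $\mc P$, and $\mc P'\Om=\mc P\Om$.

For $y\ge0$, $\alpha_y$ multiplies the test functions of species $1$ by $\exp(-y\e^\be)$, which is bounded on $|\Im\be|\le\pi/2$. By Gaussian convolution, such a product is a limit of elements of $\mc T$ in every exponentially weighted $L^2$ norm on the two edges of that strip. Hence
\[
\mc M_y:=\alpha_y(\mc M)\subset\mc M,\qquad \Delta^{1/4}\alpha_y(B)\Om=\e^{-yP}\Delta^{1/4}B\Om\quad\text{for }B\in\mc M .
\]
One should think of $\mc M_y$ as the algebra of the half-line $]y;\infty[$ on a light ray.

\subsection{Local vectors}

A \emph{generalised vector of spin $s\ge1$} is a family of components $v_n$ which obey the exchange relations implied by \eqref{ZF}, vanish where $P=0$, and satisfy
\[
v_n(\be_1+t,\dots,\be_n+t)=\e^{st}v_n(\be_1,\dots,\be_n),\qquad \tn v^2:=\sum_n\frac1{n!}\int|v_n|^2\,\delta(\ln P)\,\d^n\be<\infty .
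\]
For a function $\varphi$ one then has
\begin{equation}\label{norm}
\|\varphi(P)v\|^2=\tn v^2\int_0^\infty|\varphi(p)|^2p^{2s-1}\d p .
\end{equation}
So $\tau_v(A)=\langle v,A\Om\rangle$ is defined on $\mc P$. For integer $s$, continuing $\tau_v\circ\sigma_t=\e^{st}\tau_v$ in $t$ gives $\tau_v\circ\varsigma=\tau_v$.

\begin{defin}
A generalised vector $v$ of integer spin is
\begin{itemize}
\item \emph{even} if each species occurs an even number of times in its non-zero components;
\item \emph{Hermitian} if $\tau_v(A^*)=\overline{\tau_v(A)}$ for all $A\in\mc P$;
\item \emph{local} if $\tau_v(AA_1)=\tau_v(A_1\varsigma(A))$ for all $A,A_1\in\mc P$.
\end{itemize}
\end{defin}

Locality is the cyclicity axiom for form factors, written so that it also includes the kinematic poles. The next lemma relates it to commutators; compare \cite{BC}.

\begin{lemma}\label{comm}
Let $v$ have integer spin. For $A\in\mc P$ and $A'\in\mc P'$, put
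\[
D_v(A,A')=\langle v,AA'\Om\rangle-\langle A^*A'^*\Om,v\rangle .
\]
Then $v$ is Hermitian if and only if $D_v(1,\cdot)=0$. In that case, if $A_1\in\mc P$ satisfies $A_1\Om=A'\Om$, then
\[
D_v(A,A')=\tau_v(AA_1)-\tau_v(A_1\varsigma(A)).
\]
\end{lemma}

\Proof By Tomita's theory, $A'^*\Om=\Delta A_1^*\Om=\varsigma(A_1^*)\Om$. Therefore $\langle A^*A'^*\Om,v\rangle$ is the complex conjugate of $\tau_v\big((\varsigma^{-1}(A_1)A)^*\big)$. Both claims now follow from $\tau_v\circ\varsigma=\tau_v$. \qed

\begin{defin}\label{adm}
A Hermitian generalised vector $R$ of spin $1$ is \emph{admissible of index $\kappa\in\{0,1\}$} if the following two conditions hold.
\begin{itemize}
\item[{\rm(i)}] One has $R=-\i\int_\R\e^tU(t)\mathbf y\,\d t$, where $\mathbf y=\sum_{l\ge0}\Delta^{1/4}B_l\Om$ with self-adjoint $B_l\in\mc M$, and
\begin{equation}\label{A1}
\|B_l\|\le C2^l,\qquad\|B_l\Om\|\le C\e^{-2^l},\qquad\|\mathbf 1_{P\le p}\,\mathbf y\|\le C\exp(-p^{-1/4})\quad(p>0).
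\end{equation}
\item[{\rm(ii)}] For all $A,A_1\in\mc P$,
\begin{equation}\label{A2}
\tau_R(AA_1)-\tau_R(A_1\varsigma(A))=\kappa\,\omega([P,A]A_1).
\end{equation}
\end{itemize}
\end{defin}

By the last bound in \eqref{A1}, the integral in (i) converges in norm after applying $\mathbf 1_{P\le p}$, and $\tn R\le C'$ with $C'$ depending only on $C$. For $\kappa=1$, $R$ will be the vector created by the momentum carried by a half-line.

\section{The free field representation and uniform bounds on the series}\label{sec3}

Sections \ref{sec31}--\ref{sec33} concern the staircase. All constants are independent of $\theta_0$.

\subsection{The vertex operators}\label{sec31}

Since $g\ge1-1/\cosh(\pi\la/2)$, the function $\nu(\la)=\big(g(\la)/(2\la\sinh\pi\la)\big)^{1/2}$ is real and satisfies
\begin{equation}\label{nu}
\nu(\la)^{-2}\le C(1+|\la|)\cosh^2(\pi\la/2).
\end{equation}
On the bosonic Fock space over $L^2(\R,\d\la)$, with vacuum $\Om_{\rm b}$, define
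\[
\phi(x)=\int_\R\nu(\la)\e^{\pi\la/2}\big(\e^{-\i\la x}b^*(\la)+\e^{\i\la x}b(\la)\big)\d\la,\qquad \mf a^\eps(x)=\frac{\i\eps\mc N}{\sqrt{2\pi}}:\!\e^{\i\eps\phi(x)}\!:\,,\quad\eps=\pm .
\]
By \eqref{Fmin}, $\langle\phi(x)\phi(x')\rangle=-\ln F(x-x'+\i0)$. Hence
\begin{equation}\label{coul}
\big\langle\mf a^{\eps_1}(x_1)\cdots\mf a^{\eps_n}(x_n)\big\rangle=\prod_j\frac{\i\eps_j\mc N}{\sqrt{2\pi}}\prod_{j<l}F(x_j-x_l+\i0)^{\eps_j\eps_l}.
\end{equation}

The $\mf a^\eps$ are operator-valued distributions, and $\mf a^-$ is adjoint to $\mf a^+$. To see this, replace $\nu$ by $\nu\e^{-\eta|\la|}$, which turns them into multiples of Weyl operators. Each two-body factor is then holomorphic for $0<\Im(x_j-x_l)<1$ and bounded by $C_{\theta_0}/\Im(x_j-x_l)$, uniformly in the regularisations. The boundary values of the products therefore converge as distributions. So smeared products applied to $\Om_{\rm b}$ converge in norm, also with Weyl operators inserted.

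By \eqref{Fid}, $F'(0)=-\i\mc N^2$, so that
\[
\frac{\mc N^2}{2\pi}\Big\{\frac1{F(x+\i0)}-\frac1{F(x-\i0)}\Big\}=\delta(x).
\]
Together with $F(x)=S(x)F(-x)$, this shows that $(\mf a^+,\mf a^-)$ obey the same relations \eqref{ZF} as $(Z^\dagger,Z)$. Given a polynomial $A$ in the $\Phi(f)$, let $A_{\rm b}$ be the result of this substitution.

For a function $u$, let $\delta_u$ be the derivation which multiplies $\mf a^\eps(x)$ by $\i\eps u(x)$. It preserves \eqref{ZF}. It is a $*$-derivation when $u$ is real on $\R$.

\subsection{The Wick expansion}

For real $w$, let $\mathbf Y[w]$ be the family of components $\i Y_n[w]$.

\begin{lemma}\label{wick}
Let $u$ be real on $\R$ and holomorphic of at most exponential growth on $|\Im\be|\le\pi/2$. Put $w=\frac12\big(u(\cdot+\frac{\i\pi}2)+u(\cdot-\frac{\i\pi}2)\big)$. For every polynomial $A$,
\[
\langle A_{\rm b}\rangle=\omega(A),\qquad\langle\delta_uA_{\rm b}\rangle=\langle\mathbf Y[w],\Delta^{1/4}A\Om\rangle .
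\]
\end{lemma}

\Proof Let $K$ be holomorphic and rapidly decaying for $|\Im\be_j|\le\pi/2$. Put
\[
W_n(K)=\sum_{\eps}\int_{\R^n}\d^nx\;K\big(x-\tfrac{\i\pi}2\eps\big)\prod_{\substack{j<l\\ \eps_j=-,\ \eps_l=+}}S(x_l-x_j)\prod_{\eps_j=+}Z^\dagger(x_j)\prod_{\eps_j=-}Z(x_j),
\]
where each product of operators is ordered by increasing $j$. The relations \eqref{ZF} and $S(\i\pi-\be)=S(\be)$ give $\Phi(f)W_n(K)=W_{n+1}(f\otimes K)+W_{n-1}(K')$, where
\begin{equation}\label{rec}
K'(\be)=\sum_{l=1}^n\int_\R f(x+\tfrac{\i\pi}2)\prod_{j<l}S(\be_j+\tfrac{\i\pi}2-x)\;K(\be_1,\dots,\be_{l-1},x-\tfrac{\i\pi}2,\be_l,\dots,\be_{n-1})\,\d x .
\end{equation}
The kernel $K'$ has the same analyticity as $K$. Thus $A=\sum_nW_n(K_n)$. Since only \eqref{ZF} was used, $A_{\rm b}$ has the same expansion. In the Fock space $\mf h$,
\[
\omega(A)=K_0,\qquad\Delta^{1/4}A\Om=\sum_n\int K_n(\be)\,Z^\dagger(\be_1)\cdots Z^\dagger(\be_n)\Om\,\d^n\be .
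\]

Now insert \eqref{coul} into $\langle W_n(K)_{\rm b}\rangle$ and move the contours to $x_j=\be_j+\i\pi\eps_j/2$. Differences of variables of equal sign stay real. If $\eps_j=+$ and $\eps_l=-$, the difference $x_j-x_l$ enters only through $1/F$ and $S$, and it moves from $\R+\i0$ to $\R+\i\pi$. No singularity is crossed.

By \eqref{Fid}, each pair $j<l$ then contributes $F(\be_{jl})\{1+\i\mf s(\eps_j-\eps_l)/(2\sinh\be_{jl})\}$. For $n\ge1$ the sum over $\eps$ vanishes by Lemma \ref{zero}, which proves the first identity. The derivation $\delta_u$ inserts the factor
\[
\sum_j\i\eps_j\,u\big(\be_j+\tfrac{\i\pi}2\eps_j\big)=\i\sum_j\eps_jw(\be_j)+(\text{a term independent of }\eps).
\]
The last term drops out by the same lemma, and the second identity follows. \qed

In particular, $A\Om\mapsto A_{\rm b}\Om_{\rm b}$ embeds $\mf h$ isometrically into the bosonic Fock space. The embedding intertwines $U(t)$ with the second quantisation of $\e^{-\i\la t}$. Hence it intertwines $\Delta$ with the second quantisation $\Delta_{\rm b}$ of $\e^{-2\pi\la}$.

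\subsection{The uniform bounds}\label{sec33}

\begin{prop}\label{bounds}
For real $w\in H^1(\R)$ one has $\|\mathbf Y[w]\|\le C\|w\|_{H^1}$. The family $R$ with components $\frac14Y_n[\exp]$ is admissible of index $1$, with constants in \eqref{A1} that do not depend on $\theta_0$. Its even part $R_{\rm e}$ is admissible of index $1$. Its odd part $R_{\rm o}$ is non-zero and admissible of index $0$.
\end{prop}

\Proof \emph{Bessel's inequality.} Write $w(\be)=\int\hat w(\la)\e^{-\i\la\be}\d\la$. Assume first that $\hat w$ is smooth and compactly supported. Define $u$ by $\hat u=\hat w/\cosh(\pi\la/2)$, and put
\[
X=b^*(\eta)+b(\eta),\qquad\bar\eta=\hat u\,\e^{-\pi\la/2}/\nu .
\]
Then $\langle X\phi(x)\rangle=u(x)$. Since $u$ is real, $X$ commutes with $\phi$. Wick's theorem and Lemma \ref{wick} give
\begin{equation}\label{XA}
\langle X\Om_{\rm b},A_{\rm b}\Om_{\rm b}\rangle=\langle\delta_uA_{\rm b}\rangle=\langle\mathbf Y[w],\Delta^{1/4}A\Om\rangle .
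\end{equation}
The left side is at most $\|\Delta_{\rm b}^{-1/4}X\Om_{\rm b}\|\,\|\Delta^{1/4}A\Om\|$ in modulus, and $\Delta^{1/4}\mc P\Om$ is dense. By \eqref{nu},
\[
\|\mathbf Y[w]\|^2\le\int|\hat u|^2\nu^{-2}\,\d\la\le C\int(1+|\la|)|\hat w|^2\,\d\la .
\]
Convergence in $H^1$ implies pointwise convergence of $Y_n[w]$. Fatou's lemma thus extends the bound to all real $w\in H^1$.

\emph{Condition} (i). Let $w_0(\be)=C_0\,\e^{\be}\exp(-2\cosh(\be/2))$, with $C_0$ fixed by $\int\e^tw_0(\be-t)\,\d t=\e^\be$. Put $\mathbf y=-\frac14\mathbf Y[w_0]$. Then $R=-\i\int\e^tU(t)\mathbf y\,\d t$, component by component.

The function $Y_n[w]$ depends only on the values $w(\be_j)$, and $P\le p$ forces all $\be_j\le\ln p$. In $\mathbf 1_{P\le p}\,\mathbf y$ one may therefore cut $w_0$ off smoothly between $\ln p$ and $1+\ln p$. The $H^1$ bound then gives the last estimate in \eqref{A1}.

Now define $X$ as above for $w=-w_0/4$. This function is holomorphic and decaying on $|\Im\be|<\pi$, so \eqref{nu} yields
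\[
\|\eta\|^2\le C\int(1+|\la|)\e^{\pi|\la|}|\hat w|^2\,\d\la\le C .
\]
Thus $X$ is a Gaussian variable of bounded variance, and \eqref{XA} holds for it. Let $X_l=X\mathbf 1(2^l-1\le|X|<2^{l+1}-1)$, and let $B_l'$ be the compression of $X_l$ to $\mf h$. Then $\|B'_l\|\le2^{l+1}$ and $\|B_l'\Om\|\le C\e^{-2^l}$.

Bounded functions of $X$ commute with $\Phi(f)_{\rm b}$ between vectors of the form $A_{\rm b}\Om_{\rm b}$. So $B_l'$ commutes with $\Phi(f)$ on the core $\mc P\Om$, which means that $B'_l\in\mc M'$. Put $B_l=JB_l'J\in\mc M$. One has $B_l'\Om=\Delta^{1/2}B_l\Om$, and \eqref{XA} becomes $\mathbf y=\sum_l\Delta^{1/4}B_l\Om$.

\emph{Condition} (ii). Take $u(\be)=-\be\e^\be/(2\pi)$, for which $w=\frac14\exp$. Lemma \ref{wick} and a common shift of all rapidities by $\i\pi/2$ give $\tau_R(A)=\langle\delta_uA_{\rm b}\rangle$. In particular, $R$ is Hermitian.

Shifting contours in \eqref{coul} and using $F(\be+2\i\pi)=F(-\be)$ shows that $\langle CC_1\rangle=\langle C_1\varsigma(C)\rangle$ for all polynomials $C,C_1$ in the $\mf a^\pm$ smeared with functions of $\mc T$. Moreover $\delta_u\circ\varsigma=\varsigma\circ\delta_{u(\cdot-2\i\pi)}$. Hence
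\[
\tau_R(AA_1)-\tau_R(A_1\varsigma(A))=\big\langle(\delta_{u-u(\cdot-2\i\pi)}A_{\rm b})\,A_{1\rm b}\big\rangle .
\]
Here $u-u(\cdot-2\i\pi)=-\i\exp$, and $\delta_{-\i\exp}A_{\rm b}=[P,A]_{\rm b}$. This proves \eqref{A2} with $\kappa=1$.

Finally, the parity of the particle number implements the automorphism $\Phi\mapsto-\Phi$, which preserves $\omega$, $P$ and $U(t)$. Taking even and odd parts of $B_l$ and of \eqref{A2} gives the claims on $R_{\rm e}$ and $R_{\rm o}$. The latter is non-zero because $Y_1[\exp]\ne0$. \qed

Let $\bar P=\sum_j\e^{-\be_j}$ and $W(x)=\frac14\int_x^\infty t^3K_0(t)\,\d t$, where $K_0$ is the modified Bessel function. The function $W$ decreases strictly from $1$ to $0$. Integrating over the overall rapidity in \eqref{G} produces the factor $2K_0(mr\sqrt{P\bar P})$. Since $x^4K_0(x)$ is bounded, the series converges and $G(r)\le Cr^{-4}$. Furthermore,
\begin{equation}\label{cW}
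c_{\theta_0}(r)=48\pi^2\sum_n\frac1{n!}\int|R_{{\rm e},n}|^2\;W\big(mr\sqrt{P\bar P}\big)\,\delta(\ln P)\,\d^n\be .
\end{equation}

\subsection{The limit $\theta_0\to\infty$}

Let $\chi$ be a finite-particle vector of a chain, written as an integral of creation operators against $L^2$ kernels. Let $\chi^{\theta_0}$ be the staircase vector obtained on replacing $Z_a^\dagger(\be)$ by $Z^\dagger(\be-(a-1)\theta_0)$. The same replacement, applied to $Z_a^\dagger$ and $Z_a$, turns a polynomial $A$ of the chain into a polynomial $A^{\theta_0}$.

The expansion \eqref{rec} holds for the chains as well. The scattering functions converge boundedly, and contractions between different clusters tend to zero. By dominated convergence,
\begin{equation}\label{asym}
\langle\chi^{\theta_0},\chi_1^{\theta_0}\rangle\to\langle\chi,\chi_1\rangle,\qquad\|A^{\theta_0}\Om-(A\Om)^{\theta_0}\|\to0 .
\end{equation}
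The second limit also holds with $\Delta^{1/4}$ inserted.

\begin{prop}\label{limit}
Every sequence $\theta_0\to\infty$ has a subsequence with the following property. For every $k$, the chain of length $k$ has an even admissible vector $R^{(k)}$ of index $1$ such that
\[
\langle R_{\rm e},\chi^{\theta_0}\rangle\to\langle R^{(k)},\chi\rangle
\]
for all even $\chi$ with compactly supported kernels. The vector $R^{(k-1)}$ is the part of $R^{(k)}$ which contains no particle of species $k$.
\end{prop}

\Proof The norms of $\mathbf y$ and $B_l'$ are bounded uniformly in $\theta_0$. By \eqref{asym} and a diagonal extraction, one may assume that for all $k$ and $l$
\[
\langle\mathbf y,\chi^{\theta_0}\rangle\to\langle\mathbf y^{(k)},\chi\rangle,\qquad\langle A^{\theta_0}\Om,B_l'A_1^{\theta_0}\Om\rangle\to\langle A\Om,B_l'^{(k)}A_1\Om\rangle,
\]
with $\mathbf y^{(k)}$ a vector and $B_l'^{(k)}$ bounded self-adjoint operators of the chain.

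These operators commute with the $\Phi_a(f)$ on $\mc P\Om$, so they belong to $\mc M'$. Put $B^{(k)}_l=JB'^{(k)}_lJ$. The bounds \eqref{A1} pass to the limit. For the last one, note that if $\chi$ has compact support in $\{P<p\}$, then $\chi^{\theta_0}$ is eventually supported in $\{P<p\}$. Dominated convergence in $l$ gives $\mathbf y^{(k)}=\sum_l\Delta^{1/4}B_l^{(k)}\Om$.

Put $R^{(k)}=-\i\int\e^tU(t)\mathbf y^{(k)}\d t$. Splitting the spectrum of $P$ at $\e^{t/2}$ and using \eqref{A1}, one finds
\[
|\langle U(t)\mathbf y,A^{\theta_0}\Om\rangle|\le C_{A,N}\,\e^{-Nt}\qquad\text{for }t\ge0\text{ and every }N,
\]
uniformly in $\theta_0$. The same bound holds for $\chi^{\theta_0}$. By dominated convergence, $\tau_R(A^{\theta_0})\to\tau_{R^{(k)}}(A)$ and $\langle R,\chi^{\theta_0}\rangle\to\langle R^{(k)},\chi\rangle$.

On a factor of species $a$, the commutator with $P$ produces the coefficient $\e^{-(a-1)\theta_0}$, so only species $1$ survives. Hence \eqref{A2} and Hermiticity pass to the limit. It remains to average over the $2^k$ symmetries $\Phi_a\mapsto\pm\Phi_a$, which preserves admissibility. The last claim holds by construction. \qed

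\section{The stress tensor on the light ray}\label{sec4}

This section applies both to the staircase and to the chains.

\subsection{Rapid series}

Call $X\in\mc M$ \emph{smooth} if $t\mapsto\sigma_t(X)$ is smooth in norm. Let $\|X\|_N$ be the largest norm of the derivatives of order at most $N$ at $t=0$. A \emph{rapid series} is a formal sum $\sum_{n\ge0}X_n$ of smooth elements such that, for some $a,\delta>0$ and all $N$,
\[
\|X_n\|_N\le C_N\e^{an},\qquad\|\Delta^{1/4}X_n\Om\|\le C\exp(-\e^{\delta n}).
\]
The adjoint series is rapid too, since $\|\Delta^{1/4}X^*\Om\|=\|\Delta^{1/4}X\Om\|$.

\begin{lemma}\label{rapid}
If $X^1,\dots,X^r$ are rapid series, then $\sum_{n_1,\dots,n_r}\|X^1_{n_1}\cdots X^r_{n_r}\Om\|<\infty$. Rapid series thus generate a $*$-algebra $\mc A$ of operators on the domain $\mc D=\mc A\Om$. If $C\in\mc A$ and $C\Om=0$, then $C=0$.
\end{lemma}

\Proof Let $\psi$ be a Schwartz function whose Fourier transform equals $1$ near $0$ and is supported in $[-1;1]$. For $\Lambda\ge1$ put $X^\Lambda=\int\Lambda\psi(\Lambda t)\sigma_t(X)\,\d t$. Then $X^\Lambda$ is entire for $\sigma$, and
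\[
\|X-X^\Lambda\|\le C_N\Lambda^{-N}\|X\|_N,\quad\|\sigma_z(X^\Lambda)\|\le C\e^{\Lambda|\Im z|}\|X\|,\quad\|X^\Lambda\Om\|\le C\e^{\pi\Lambda/2}\|\Delta^{1/4}X\Om\| .
\]
Write $\|X^1_{n_1}\cdots X^r_{n_r}\Om\|^2$ as the expectation of a product of $2r$ factors, and replace each factor $X$ by $X^\Lambda$. Let $n=\max_jn_j$. The KMS condition moves a factor of index $n$ to the right end, at the price of a factor $\e^{4\pi r\Lambda}$. The squared norm is therefore at most
\[
C_N\,\e^{2ran}\big\{\Lambda^{-N}+\e^{(4r+1)\pi\Lambda}\exp(-\e^{\delta n})\big\}.
\]
Taking $\Lambda=\e^{\delta n/2}$ and $N$ large proves summability.

Each $C\in\mc A$ is thus the limit on $\mc D$ of elements $C_n\in\mc M$, with $C_n^*\to C^*$ on $\mc D$. Suppose $C\Om=0$. For $\chi\in\mc D$ and $B'\in\mc M'$,
\[
\langle C^*\chi,B'\Om\rangle=\lim\langle\chi,B'C_n\Om\rangle=0 .
\]
Since $\mc M'\Om$ is dense, $C^*=0$, and so $C=0$. \qed

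\subsection{The field attached to an admissible vector}

For $h\in\mc C_c^\infty(\R)$, write $\check h(p)=\int h(y)\e^{\i yp}\d y$.

\begin{prop}\label{field}
Let $R$ be admissible of index $\kappa$. There is a Hermitian operator-valued distribution $h\mapsto\mathsf R(h)\in\mc A$ on $]0;\infty[$ such that $\mathsf R(h)\Om=\check h(P)R$. It is covariant under positive translations, and under dilations with dimension $1$. If $\operatorname{supp}h\subset[y;\infty[$, then $\mathsf R(h)$ is a rapid series with terms in $\mc M_y$.

If $\operatorname{supp}h\subset\,]0;y[$ and $X$ is a product of rapid series with terms in $\mc M_y$, then
\begin{equation}\label{gen}
\langle A'\Om,[\mathsf R(h),X]\Om\rangle=\kappa\Big(\int h\Big)\langle PA'\Om,X\Om\rangle\qquad\text{for all }A'\in\mc P' .
\end{equation}
\end{prop}

\Proof \emph{Construction.} Take $h$ real. Let $\zeta$ be smooth, equal to $1$ on $\R^-$ and to $0$ on $[1;\infty[$. Define
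\[
\mathsf R_n(h)=\int\d y\,h(y)\int\d t\,\zeta(t-n)\,\e^t\;\alpha_y\sigma_t\Big(\sum_{l\le n}B_l\Big).
\]
Because $\sigma_t\alpha_y=\alpha_{y\e^{-t}}\sigma_t$, derivatives along $\sigma$ fall on $h$ and on $\zeta(t-n)\e^t$. Hence $\|\mathsf R_n(h)\|_N\le C_N\e^{2n}$.

Let $y_1=\min\operatorname{supp}h>0$, so that $|\check h(\i p)|\le C\e^{-y_1p}$ for $p\ge 0$. Splitting the spectrum of $P$ at $\e^{-t/2}$ and using \eqref{A1} gives
\[
\|\check h(\i P)U(t)\mathbf y\|\le C\exp(-y_1\e^{t/2})+C\exp(-\e^{t/8}).
\]
Also $\|\Delta^{1/4}B_l\Om\|\le\|B_l\Om\|\le C\e^{-2^l}$. It follows that
\[
\big\|\Delta^{1/4}\mathsf R_n(h)\Om-\i\,\check h(\i P)R\big\|\le C\exp(-\e^{n/9}).
\]
So the differences $\mathsf R_{n+1}(h)-\mathsf R_n(h)$ form a rapid series, and $\mathsf R(h)=\lim\mathsf R_n(h)$ belongs to $\mc A$. For supports in a fixed compact set, each constant depends on finitely many derivatives of $h$. This gives continuity in $h$.

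Since $R$ has spin $1$, one has $\Delta^{1/4}\check h(P)R=\i\,\check h(\i P)R$. As $\Delta^{1/4}$ is closed and injective, $\mathsf R(h)\Om=\check h(P)R$. Covariance follows from this formula and the last statement of Lemma \ref{rapid}.

\emph{Commutators.} Lemma \ref{comm} and \eqref{A2} give
\[
D_R(A,A')=\kappa\,\langle PA'^*\Om,A\Om\rangle,\qquad A\in\mc P,\ A'\in\mc P' .
\]
By \eqref{norm}, $(1+P)^{-2}R\in\mf h$. Both sides are therefore continuous in the test functions for exponentially weighted $L^2$ norms. So the identity extends to $\alpha_{y-x}(A)$ and $\alpha_{-x}(A')$ for $0<x<y$. Translate it by $x$ and integrate against $h(x)$. With $\xi=\mathsf R(h)\Om$ and $X=\alpha_y(A)$, this gives
\begin{equation}\label{weak}
\langle\xi,XA'\Om\rangle-\langle X^*A'^*\Om,\xi\rangle=\kappa\Big(\int h\Big)\langle PA'^*\Om,X\Om\rangle .
\end{equation}
Exponential series in the $\Phi_a(f)$ converge on finite-particle vectors. Hence \eqref{weak} holds when $X$ is a product of unitaries $\alpha_y(\e^{\i\Phi_a(f)})$. Each term is weakly continuous in $X$, so it holds for all $X\in\mc M_y$.

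For $B\in\mc M$ one has $\langle B\Om,A'\Om\rangle=\langle A'^*\Om,B^*\Om\rangle$. Apply this with $B=X^*\mathsf R_n(h)$ and $X$ smooth. The left side of \eqref{weak} becomes $\langle A'^*\Om,[\mathsf R(h),X]\Om\rangle$. Lemma \ref{rapid} extends the result to products of rapid series. \qed

Put $\mathsf T(f)=\mathsf R(f')$ if $\kappa=1$, and $\mathsf j(h)=\mathsf R(h)$ if $\kappa=0$. For these fields the right side of \eqref{gen} vanishes. By Lemma \ref{rapid}, they commute with every rapid series located to their right. In particular they are local, and local relative to each other.

Let $X$ be a polynomial in these fields, and let $f=1$ near the supports occurring in $X$, all of which lie in one interval on which $f=1$. The part of $f'$ to the left of this interval has integral $1$. The part to its right gives a rapid series commuting with $X$. Thus \eqref{gen} yields
\begin{equation}\label{transl}
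[\mathsf T(f),X]=[P,X].
\end{equation}
Translation invariance extends all the correlation functions to the whole line. They are homogeneous, hence tempered. So $\mathsf T$ and $\mathsf j$ are Wightman fields on $\R$, of dimensions $2$ and $1$.

\subsection{The Virasoro algebra}

I recall the standard facts on the irreducible Virasoro vacuum module $L(c,0)$.
\begin{itemize}
\item \cite{FST,Kac} Consider a Hermitian Wightman field $\mathsf T$ on $\R$ with positive energy, which obeys the Virasoro commutation relations with central charge $c$. It generates $L(c,0)$, which is then unitary. With the normalisation \eqref{transl},
\begin{equation}\label{TT}
\|\mathsf T(f)\Om\|^2=\frac c{48\pi^2}\int_0^\infty p^3|\check f(p)|^2\d p .
\end{equation}
The vectors of degree $s\ge1$ correspond bijectively to the fields of dimension $s$. These are spanned by the Taylor coefficients, on the diagonal, of the Hermitian products $\prod_{j<l}(y_j-y_l)^4\,\mathsf T(y_1)\cdots\mathsf T(y_r)$.
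\item \cite{FQS} If $L(c,0)$ is unitary, then $c\ge1$ or $c=\mf c_k$ for some $k\ge0$.
\item \cite{RC,KR} For $c\ge1$, the character of $L(c,0)$ is $\prod_{n\ge2}(1-q^n)^{-1}$. The character of $L(\mf c_k,0)$ agrees with this product below degree $(k+1)(k+2)$, and is smaller by one in that degree.
\end{itemize}

\begin{prop}\label{vir}
Let $R$ be even and admissible of index $1$. Then $\mathsf T$ generates a unitary module $L(c,0)$, with $c=48\pi^2\tn R^2$. For each $s\ge1$, its subspace of degree $s$ injects into the space of even local vectors of spin $s$.
\end{prop}

\Proof The first part is the argument of L\"uscher and Mack \cite{FST}. I repeat it because $\Om$ is not the only translation invariant vector of a chain.

By locality, $[\mathsf T(x),\mathsf T(y)]=\sum_l\delta^{(l)}(x-y)O_l(y)$, a finite sum. The field $O_l$ is obtained by smearing the commutator against $(x-y)^l$, so its smeared values lie in $\mc A$. It has dimension $3-l$. The Fourier transform of its two-point function is a homogeneous, locally finite, positive measure on $[0;\infty[$.

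For $l>3$ this forces $O_l\Om=0$. For $l=3$ it forces $O_3(y)\Om$ to be independent of $y$. That vector is then boost invariant, hence proportional to $\Om$. By Lemma \ref{rapid}, $O_l=0$ for $l>3$ and $O_3$ is a scalar.

Equation \eqref{transl} fixes $O_0$ as a multiple of $\mathsf T'$. Antisymmetry of the commutator then gives $O_2=0$ and fixes $O_1$ as a multiple of $\mathsf T$. These are the Virasoro relations. Since $\mathsf T(f)\Om=-\i P\check f(P)R$, comparing \eqref{norm} with \eqref{TT} gives the value of $c$.

Let $O$ be a Hermitian field of dimension $s\ge1$ in this module. By covariance, $O(f)\Om=\check f(P)v$ for an even generalised vector $v$ of spin $s$, and $v\neq0$ if $O\ne0$. It remains to show that $v$ is local.

Let $f$ be real and supported in $]0;y[$. Then $O(f)\Om$ is a limit of vectors $X\Om$, where $X$ is a Hermitian polynomial in $\mathsf T$ with supports in $]0;y[$. Such an $X$ commutes with the smooth elements $B$ of $\mc M_y$. Therefore, for $A'\in\mc P'$,
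\[
\langle X\Om,BA'\Om\rangle=\langle A'^*\Om,XB\Om\rangle=\langle B^*A'^*\Om,X\Om\rangle .
\]
The equality of the two extreme terms persists for $O(f)\Om$. It extends to all $B\in\mc M_{2y}$, since these are weak limits of smooth elements of $\mc M_y$. Differentiating exponentials extends it to $B=\alpha_{2y}(A)$ with $A\in\mc P$.

Now let $y\to0$, with $f\ge0$ of integral $1$. Since $(1+P)^{-s-1}v\in\mf h$, the limit is $D_v(A,A')=0$. By Lemma \ref{comm}, $v$ is Hermitian and local. \qed

\section{The counting of local vectors}\label{sec5}

Let $(q)_n=\prod_{j=1}^n(1-q^j)$, and let $\genfrac{[}{]}{0pt}{}{N}{n}$ be the Gaussian binomial coefficient, which vanishes for $n>N$. With $n_{k+1}=0$, put
\begin{equation}\label{ferm}
\chi_k(q)=\sum_{n_1,\dots,n_k\in\{0,2,4,\dots\}}q^{\frac12\sum_an_a(n_a-n_{a+1})}\,\frac1{(q)_{n_1}}\prod_{a=2}^k\genfrac{[}{]}{0pt}{}{(n_{a-1}+n_{a+1})/2}{n_a}.
\end{equation}
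This series is the character of $L(\mf c_k,0)$. The identity was conjectured in \cite{KKMM} and proved by Berkovich \cite{Be}.

\begin{prop}\label{count}
In the chain of length $k$, the dimension of the space of even local vectors of spin $s\ge1$ is at most the coefficient of $q^s$ in $\chi_k$. In the staircase, the even local vectors of spin $2$ form a space of dimension at most $1$.
\end{prop}

\Proof Filter the space by the least total particle number $n$ for which a component is non-zero. It suffices to bound the dimension of the possible lowest components. Let $v_n$ be one of them, with $n_a$ particles of species $a$. By \eqref{norm},
\begin{equation}\label{L2}
\int|v_n|^2(1+P)^{-2s-1}\d^n\be<\infty .
\end{equation}

\emph{Cyclicity.} Apply locality to $A=\Phi_{a_1}(f)$ and to a monomial $A_1$ of degree $n-1$. All lower components vanish, so only the $n$-particle terms contribute. For almost all $\be_2,\dots,\be_n$ one obtains
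\[
\int v_n(\be_1,\dots,\be_n)f(\be_1)\,\d\be_1=\int v_n(\be_2,\dots,\be_n,\be_1)f(\be_1+2\i\pi)\,\d\be_1,\qquad f\in\mc T .
\]
Here the species labels move with the rapidities. By Lemma \ref{strip}, $v_n$ extends holomorphically to $0<\Im\be_1<2\pi$, with at most exponential growth, and
\[
v_n(\be_1+2\i\pi,\be_2,\dots,\be_n)=v_n(\be_2,\dots,\be_n,\be_1).
\]

\emph{Removal of the scattering phases.} For the staircase, put $E_{11}(\be)=F(\be)/\sinh(\be/2)$. For a chain, put $E_{a,a+1}(\be)=E(\be)$ and $E_{a+1,a}(\be)=E(2\i\pi-\be)$, and let all other $E_{ab}$ equal $1$. Here
\[
\ln E(\be)=\frac\be4+\int_0^\infty\frac{\d\la}\la\,\frac{\cos(\la(\i\pi-\be))-1}{2\cosh(\pi\la/2)\sinh\pi\la}.
\]
For real $\be$ one finds $\ln E(\be+2\i\pi)-\ln E(\be)=2\i\arctan(\e^{-\be})$. Equivalently, $E(\be)=S_{a,a+1}(\be)E(\be+2\i\pi)$.

In both systems the $E_{ab}$ are holomorphic and free of zeroes on the closed strip, and
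\[
E_{ab}(\be)=(-1)^{\delta_{ab}}S_{ab}(\be)E_{ba}(-\be),\qquad E_{ab}(\be+2\i\pi)=E_{ba}(-\be).
\]
On that strip, $|E(\be)|\asymp\min(1,\e^{\Re\be/2})$. In the staircase, $|E_{11}(\be)|\asymp\e^{-|\Re\be|/2}$.

Put $Q=v_n\big/\prod_{j<l}E_{a_ja_l}(\be_{jl})$. This function is antisymmetric under the exchange of two particles of the same species, and symmetric under the exchange of adjacent particles of different species. All $n_a$ are even, so cyclicity says that $Q$ changes sign under $\be_1\mapsto\be_1+2\i\pi$. Hence $Q$ is entire in $\be_1$, and its growth makes it a finite sum of exponentials $\e^{\mu\be_1}$ with $\mu\in\mathbb Z+\frac12$.

By symmetry, the same holds in each variable. The bound \eqref{L2} confines the exponents to a fixed finite set. So $Q$ is a Laurent polynomial in the $\e^{\be_j/2}$, homogeneous of degree $s$ in the $\e^{\be_j}$.

\emph{The chain.} Let a variable of species $a$ tend to $-\infty$. The product of the $E$'s is then of order $\e^{n_{a+1}\be/2}$, so \eqref{L2} requires $\mu\ge\frac12(1-n_{a+1})$.

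If $a\ge2$, the variable does not enter $P$, and one may also let it tend to $+\infty$. The product is then of order $\e^{-n_{a-1}\be/2}$, which gives $\mu\le\frac12(n_{a-1}-1)$. For $a\ge2$ there are thus $(n_{a-1}+n_{a+1})/2$ allowed exponents.

Antisymmetry requires $n_a$ distinct exponents for species $a$. The smallest total degree is
\[
\sum_a\Big\{\frac{n_a(1-n_{a+1})}2+\frac{n_a(n_a-1)}2\Big\}=\frac12\sum_an_a(n_a-n_{a+1}).
\]
The generating function of all choices is exactly the summand of \eqref{ferm}.

\emph{The staircase.} Here integrability at $-\infty$ requires $\mu\ge1-\frac{n-1}2$. The smallest total degree is therefore $n$, and it is attained once. For $s=2$, the only possibility is $n=2$, with $Q$ unique up to a factor. \qed

\section{The central charges and the proof of the main theorems}\label{sec6}

\subsection{The central charge of the chains}

\begin{prop}\label{ck}
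For every $k\ge1$, one has $48\pi^2\tn{R^{(k)}}^2=\mf c_k$. The vector $R^{(k)}$ does not depend on the subsequence chosen in Proposition \ref{limit}.
\end{prop}

\Proof Put $\gamma_k=48\pi^2\tn{R^{(k)}}^2$ and $\gamma_0=0$.

\emph{Upper bound.} By Propositions \ref{vir} and \ref{count}, the module $L(\gamma_k,0)$ is unitary, and its character is bounded coefficient-wise by $\chi_k$. Compare the coefficients of degree $(k+1)(k+2)$. This excludes $\gamma_k\ge1$, and also $\gamma_k=\mf c_l$ with $l>k$. Hence $\gamma_k\in\{\mf c_0,\dots,\mf c_k\}$.

\emph{Lower bound.} I claim that $R^{(k)}$ has a non-zero component containing species $k$. For $k=1$ this is clear, since the right side of \eqref{A2} does not vanish identically. Let $k\ge2$. Assume that the claim holds for $k-1$ and fails for $k$.

Let $A_2$ be a polynomial in the fields of the species $a<k$. Apply \eqref{A2} to $A=\Phi_k(f)$ and $A_1=\Phi_k(f_1)A_2$. Its right side is zero, because $[P,\Phi_k(f)]=0$. By assumption, only vectors without species $k$ contribute to the left side. Put
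\[
\psi(x)=f_1(x+\tfrac{\i\pi}2)\,f(x+\tfrac{3\i\pi}2),\qquad\Gamma_x=\prod_jS_{a_jk}(\be_j-x),
\]
where $\Gamma_x$ acts by multiplication on wave functions. By \eqref{ZF}, the parts of $AA_1\Om$ and of $A_1\varsigma(A)\Om$ without species $k$ are respectively
\[
\int\psi(x)\,\d x\;A_2\Om\qquad\text{and}\qquad\int\psi(x)\,\Gamma_xA_2\Om\,\d x .
\]
Since $f$, $f_1$ and $A_2$ are arbitrary, $(\Gamma_x-1)R_n^{(k-1)}=0$ for all $x$ and all $n$. But $\Gamma_x\ne1$ almost everywhere on configurations which contain species $k-1$. This contradicts the induction hypothesis and proves the claim.

It follows that $\gamma_k>\gamma_{k-1}$. Together with the upper bound, this gives $\gamma_k=\mf c_k$ by induction.

\emph{Uniqueness.} By \eqref{A2}, the difference of two subsequential limits is an even local vector of spin $1$. The coefficient of $q$ in $\chi_k$ is zero, so this difference vanishes. \qed

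\noindent{\it Proof of Theorem \ref{main2} --- \ } Uniqueness of the limit gives convergence along the whole family $\theta_0\to\infty$. Propositions \ref{vir} and \ref{ck} give the module $L(\mf c_k,0)$. The injection of Proposition \ref{vir} is onto, since its source already has the maximal dimension allowed by Proposition \ref{count}. \qed

\subsection{The total mass of the series}

To exclude a loss of mass as $\theta_0\to\infty$, one needs the value of the full sum \eqref{cW} at $r=0$.

\begin{prop}\label{one}
For every $\theta_0$, one has $48\pi^2\tn{R_{\rm e}}^2=1$.
\end{prop}

\Proof Let $\mathsf T$ and $\mathsf j$ be the fields attached to $R_{\rm e}$ and $R_{\rm o}$. Apply the L\"uscher--Mack argument to the field $\mathsf j$, which has dimension $1$. It shows that $[\mathsf j(x),\mathsf j(y)]$ is a scalar multiple of $\delta'(x-y)$. The scalar is non-zero, because $R_{\rm o}\ne0$ and $P\ge0$.

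Thus $\mathsf j$ is a free $U(1)$ current. Its Sugawara field $\mathsf T_0$, a multiple of $:\!\mathsf j^2\!:$, has central charge $1$ and generates the translations of $\mathsf j$. It is a Taylor coefficient of the Hermitian product $(y_1-y_2)^2\,\mathsf j(y_1)\mathsf j(y_2)$. The proof of Proposition \ref{vir} therefore shows that it creates a Hermitian, even, local vector of spin $2$.

The same is true of $\mathsf T$, whose vector is non-zero. By Proposition \ref{count}, $\mathsf T_0(f)\Om=\mu\,\mathsf T(f)\Om$ for some real $\mu$. Hence
\[
\omega\big([\mathsf T_0(f),\mathsf j(h_1)\mathsf j(h_2)]\big)=\mu\,\omega\big([\mathsf T(f),\mathsf j(h_1)\mathsf j(h_2)]\big).
\]
Choose $f=1$ on an interval containing $\operatorname{supp}h_1$, and $f=0$ on an interval containing $\operatorname{supp}h_2$. By \eqref{transl} and locality, both expectations equal $\omega([P,\mathsf j(h_1)]\mathsf j(h_2))$. This does not vanish identically, so $\mu=1$. The claim follows from \eqref{TT}. \qed

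\subsection{Proof of Theorem \ref{main}}

Convergence of \eqref{G} was shown in Section \ref{sec33}. Fix a real $\varphi\in\mc C_c^\infty(]0;\infty[)$ with $\int\varphi(p)^2p\,\d p=48\pi^2$. Put $\xi=\varphi(P)R_{\rm e}$ and $\xi^{(K)}=\varphi(P)R^{(K)}$. By \eqref{norm}, \eqref{cW} and Propositions \ref{ck} and \ref{one},
\[
\|\xi\|^2=1,\qquad\|\xi^{(K)}\|^2=\mf c_K,\qquad c_{\theta_0}(r)=\big\langle\xi,W\big(mr\sqrt{P\bar P}\big)\xi\big\rangle .
\]

Fix $k$ and $\eps>0$. Choose $K>k$ with $\mf c_K>1-\eps$. Choose an even finite-particle vector $\chi$, with compactly supported kernels that all contain species $1$, such that $\|\chi-\xi^{(K)}\|^2<\eps$. By Proposition \ref{limit} and \eqref{asym},
\[
\lim_{\theta_0\to\infty}\|\xi-\chi^{\theta_0}\|^2=1-\mf c_K+\|\chi-\xi^{(K)}\|^2<2\eps .
\]
Since $0\le W\le1$, one may replace $\xi$ by $\chi^{\theta_0}$ in the formula for $c_{\theta_0}$, with an error $\mathrm O(\sqrt\eps)$.

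Take $mr=\rho\,\e^{-k\theta_0/2}$. Consider a component of $\chi$ whose largest species is $a$, and let $\bar P_a$ be the sum of $\e^{-\be_j}$ over its particles of that species. On the corresponding part of $\chi^{\theta_0}$,
\[
m^2r^2P\bar P=\rho^2\,\e^{(a-1-k)\theta_0}\,P\bar P_a\,(1+\mathrm o(1)),
\]
where $P$ on the right is that of the chain. The weight $W$ thus tends to $1$ if $a\le k$, to $W(\rho\sqrt{P\bar P_{k+1}})$ if $a=k+1$, and to $0$ if $a>k+1$. Letting $\eps\to0$ gives the limit in \eqref{cross}, with
\[
\mc C_k(\rho)=\mf c_k+48\pi^2\sum_n\frac1{n!}\int_{n_{k+1}>0}\big|R^{(k+1)}_n\big|^2\;W\big(\rho\sqrt{P\bar P_{k+1}}\big)\,\delta(\ln P)\,\d^n\be .
\]
Here the integral runs over the components which contain species $k+1$. By Proposition \ref{ck}, the measure against which $W$ is integrated has total mass $\mf c_{k+1}-\mf c_k>0$. So $\mc C_k$ is continuous and strictly decreasing, with the stated limits.

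Finally, let $k<x<k+1$. The function $c_{\theta_0}$ is decreasing. Hence every limit point of $c_{\theta_0}(\e^{-x\theta_0/2}/m)$ lies between $\mc C_k(\rho)$ and $\mc C_{k+1}(\rho')$, for all $\rho,\rho'>0$. Letting $\rho\to0$ and $\rho'\to\infty$ proves \eqref{stair}. \qed

\section{Conclusion}

The form factor series of the staircase model reproduces the whole unitary minimal series. Each step carries the exact weight
\[
\mf c_{k+1}-\mf c_k=\frac{12}{(k+2)(k+3)(k+4)},
\]
which is the value that the $c$-theorem assigns to the flow between two consecutive minimal models. The chiral algebra of each plateau is the minimal Virasoro algebra itself.

The results concern the stress tensor sector. I have not constructed the other primary fields, and I have not treated the finite-size staircase of the thermodynamic Bethe Ansatz. Nor have I identified the crossover functions $\mc C_k$ with those of an independently constructed perturbation of a minimal model. That last question is the analogue, for these flows, of identifying the Sinh-Gordon bootstrap with the path integral, and it is not settled here.

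\appendix
\section{Auxiliary results}

\begin{lemma}\label{zero}
For $n\ge1$,
\[
\mc K_n:=\sum_{\eps\in\{\pm1\}^n}\prod_j\eps_j\prod_{j<l}\Big\{1+\frac{\i\mf s(\eps_j-\eps_l)}{2\sinh\be_{jl}}\Big\}=0 .
\]
\end{lemma}

\Proof This identity is known, see \cite{BK}; here is a short proof. It is clear for $n=1,2$. In general, $\mc K_n$ is a symmetric rational function of the $\e^{\be_j}$, with at most simple poles. By symmetry it has no pole at $\be_1=\be_2$.

At $\be_1=\be_2+\i\pi$, only the terms with $\eps_2=-\eps_1$ are singular. For $j\ge3$, the two factors linking $j$ to $1$ and $2$ then multiply to $1+\i\mf s\eps_1/\sinh\be_{1j}$, which does not depend on $\eps_j$. The residue is therefore a multiple of $\mc K_{n-2}$, and it vanishes by induction.

As $\e^{\be_1}$ tends to $0$ or $\infty$, the sum over $\eps_1$ gives $0$. Liouville's theorem concludes the proof. \qed

\begin{lemma}\label{strip}
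Let $\e^{-N|\be|}g_0$ and $\e^{-N|\be|}g_1$ belong to $L^2(\R)$. Assume that $\int g_0f=\int g_1f(\cdot+2\i\pi)$ for all $f\in\mc T$. Then $g_0$ and $g_1$ are the boundary values, on $\R$ and $\R+2\i\pi$, of a function holomorphic in the strip between these lines. This function belongs to the Hardy space $H^2$ up to an exponential weight.
\end{lemma}

\Proof Let $\varpi(\be)=\cosh((\be-\i\pi)/4)^{-N'}$ with $N'>4N$ an integer. It is holomorphic and free of zeroes near the closed strip. Multiplication by a Gaussian, followed by Gaussian convolution, extends the hypothesis to $f=\varpi\,\e^{\i\la\be}$.

The Fourier transform of $\varpi g_0$ is therefore $\e^{-2\pi\la}$ times that of $\varpi(\cdot+2\i\pi)g_1$. Both transforms are square integrable, and the Paley--Wiener theorem gives the claim. \qed

\begin{thebibliography}{99}\small
\bibitem{ADM} C.~Ahn, G.~Delfino, G.~Mussardo, \emph{Mapping between the Sinh-Gordon and Ising models}, Phys. Lett. B 317 (1993).
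\bibitem{AL} S.~Alazzawi, G.~Lechner, \emph{Inverse scattering and local observable algebras in integrable quantum field theories}, Commun. Math. Phys. 354 (2017).
\bibitem{BK} H.~Babujian, M.~Karowski, \emph{Sine-Gordon breather form factors and quantum field equations}, J. Phys. A 35 (2002).
\bibitem{Be} A.~Berkovich, \emph{Fermionic counting of RSOS states and Virasoro character formulas for the unitary minimal series $M(\nu,\nu+1)$: exact results}, Nucl. Phys. B 431 (1994).
\bibitem{BC} H.~Bostelmann, D.~Cadamuro, \emph{Characterization of local observables in integrable quantum field theories}, Commun. Math. Phys. 337 (2015).
\bibitem{BLM} H.~Bostelmann, G.~Lechner, G.~Morsella, \emph{Scaling limits of integrable quantum field theories}, Rev. Math. Phys. 23 (2011).
\bibitem{BL} V.~Brazhnikov, S.~Lukyanov, \emph{Angular quantization and form factors in massive integrable models}, Nucl. Phys. B 512 (1998).
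\bibitem{BuL} D.~Buchholz, G.~Lechner, \emph{Modular nuclearity and localization}, Ann. Henri Poincar\'e 5 (2004).
\bibitem{Ca} J.~Cardy, \emph{Central charge and universal combinations of amplitudes in two-dimensional theories away from criticality}, Phys. Rev. Lett. 60 (1988).
\bibitem{CM} J.~Cardy, G.~Mussardo, \emph{Form factors of descendent operators in perturbed conformal field theories}, Nucl. Phys. B 340 (1990).
\bibitem{CF} O.~Castro-Alvaredo, A.~Fring, \emph{Renormalization group flow with unstable particles}, Phys. Rev. D 63 (2001).
\bibitem{DMS} G.~Delfino, G.~Mussardo, P.~Simonetti, \emph{Correlation functions along a massless flow}, Phys. Rev. D 51 (1995).
\bibitem{DST} P.~Dorey, G.~Siviour, G.~Tak\'acs, \emph{Form factor relocalisation and interpolating renormalisation group flows from the staircase model}, JHEP 03 (2015) 054.
\bibitem{FQS} D.~Friedan, Z.~Qiu, S.~Shenker, \emph{Details of the non-unitarity proof for highest weight representations of the Virasoro algebra}, Commun. Math. Phys. 107 (1986).
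\bibitem{FST} P.~Furlan, G.~Sotkov, I.~Todorov, \emph{Two-dimensional conformal quantum field theory}, Riv. Nuovo Cim. 12 (1989). This contains the 1976 theorem of M.~L\"uscher and G.~Mack.
\bibitem{HDT} D.~Horv\'ath, P.~Dorey, G.~Tak\'acs, \emph{Roaming form factors for the tricritical to critical Ising flow}, arXiv:1604.05635.
\bibitem{Kac} V.~Kac, \emph{Vertex algebras for beginners}, 2nd ed., AMS, 1998.
\bibitem{KR} V.~Kac, A.~Raina, \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}, World Scientific, 1987.
\bibitem{KW} M.~Karowski, P.~Weisz, \emph{Exact form factors in $(1+1)$-dimensional field theoretic models with soliton behaviour}, Nucl. Phys. B 139 (1978).
\bibitem{KKMM} R.~Kedem, T.~Klassen, B.~McCoy, E.~Melzer, \emph{Fermionic sum representations for conformal field theory characters}, Phys. Lett. B 307 (1993).
\bibitem{Kb} A.~Koubek, \emph{The space of local operators in perturbed conformal field theories}, Nucl. Phys. B 435 (1995).
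\bibitem{Ko} K.~K.~Kozlowski, \emph{On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions}, arXiv:2007.01740.
\bibitem{KoICM} K.~K.~Kozlowski, \emph{Bootstrap approach to 1+1 dimensional integrable quantum field theories: the case of the Sinh-Gordon model}, arXiv:2112.14274.
\bibitem{KS1} K.~K.~Kozlowski, A.~Simon, \emph{On multipoint correlation functions in the Sinh-Gordon 1+1 dimensional quantum field theory}, arXiv:2502.03894.
\bibitem{KS2} K.~K.~Kozlowski, A.~Simon, \emph{Wightman axiomatics of the bootstrap construction of the 1+1 dimensional Sinh-Gordon model}, arXiv:2511.10800.
\bibitem{Le} G.~Lechner, \emph{Polarization-free quantum fields and interaction}, Lett. Math. Phys. 64 (2003).
\bibitem{LS} G.~Lechner, C.~Sch\"utzenhofer, \emph{Towards an operator-algebraic construction of integrable global gauge theories}, Ann. Henri Poincar\'e 15 (2014).
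\bibitem{Lu} S.~Lukyanov, \emph{Free field representation for massive integrable models}, Commun. Math. Phys. 167 (1995).
\bibitem{MTW} B.~McCoy, C.~Tracy, T.~T.~Wu, \emph{Painlev\'e functions of the third kind}, J. Math. Phys. 18 (1977).
\bibitem{RC} A.~Rocha-Caridi, \emph{Vacuum vector representations of the Virasoro algebra}, in Vertex operators in mathematics and physics, Springer, 1985.
\bibitem{Sc} B.~Schroer, \emph{Modular localization and the bootstrap-formfactor program}, Nucl. Phys. B 499 (1997).
\bibitem{Sm} F.~Smirnov, \emph{Form factors in completely integrable models of quantum field theory}, World Scientific, 1992.
\bibitem{Sm2} F.~Smirnov, \emph{Counting the local fields in SG theory}, Nucl. Phys. B 453 (1995).
\bibitem{Za} A.~B.~Zamolodchikov, \emph{Irreversibility of the flux of the renormalization group in a 2D field theory}, JETP Lett. 43 (1986).
\bibitem{AlZ} Al.~B.~Zamolodchikov, \emph{Resonance factorized scattering and roaming trajectories}, preprint (1991); J. Phys. A 39 (2006).
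\end{thebibliography}

\end{document}
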